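# The critical window for polymers on high-dimensional tori, and the number of lattice animals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured finite-size scaling profile of the susceptibility and two-point function, throughout the critical window on the torus. The results cover nearest-neighbour self-avoiding walk in dimensions $d\ge5$, and spread-out lattice trees and lattice animals in dimensions $d>8$. The underlying fact is a birthday law: for $n$ of order $\sqrt V$, wrapping onto a torus of volume $V$ reduces the number of $n$-edge polymers by a factor $e^{-\kappa n^2/2V}$. The method also shows that the number of $n$-edge spread-out lattice animals in $\mathbb Z^d$, $d>8$, is asymptotic to $Cn^{-5/2}z_c^{-n}$, and that their scaling limit is integrated super-Brownian excursion.

## 1. Introduction

### 1.1 Models

We treat three models together, using a parameter $q$ with $d>4q$.

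* **Self-avoiding walk (SAW):** nearest-neighbour, $d\ge5$. Put $q=1$.
* **Lattice trees and lattice animals,** together called branched polymers (BP): finite connected subgraphs, acyclic in the case of trees, of the graph on $\mathbb Z^d$ with edges $0<\|x-y\|_\infty\le L$. Here $d>8$ and $L$ is fixed and large, as in [LS]. Put $q=2$.

A polymer $\omega$ has $|\omega|$ edges and $\|\omega\|$ vertices. Let $a_n$ be the number of $n$-edge polymers up to translation; walks are oriented.

An *arm* $\gamma$ is a polymer with two *ends*, at $0$ and at $X=X(\gamma)$. For SAW these are its endpoints. For BP they are any two vertices, possibly equal. Set
$$G_z(x)=\sum_{\gamma:\,X=x}z^{|\gamma|},\qquad \chi(z)=\sum_xG_z(x),$$
and let $z_c$ be the radius of convergence of $\chi$.

The torus $\mathbb T=(\mathbb Z/r\mathbb Z)^d$ has volume $V=r^d$. We identify it with $\Lambda=[-r/2,r/2)^d\cap\mathbb Z^d$. Define $G^{\mathbb T}_z$ and $\chi^{\mathbb T}$ using torus polymers. Let $a_n^{\mathbb T}$ be the number of $n$-edge torus polymers divided by $V$. Write $\langle x\rangle=\max(|x|,1)$.

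### 1.2 Previous results

Michta, Park and Slade [MPS], Liu and Slade [LS], and Liu, Park and Slade [LPS] conjectured that the torus models have a critical window of width $V^{-1/2}$ around $z_c$. In it, $\chi^{\mathbb T}$ and the constant "plateau" part of $G^{\mathbb T}$ should follow the profile of the complete graph, computed in [S20, LSk]. Analogous results are known for the hierarchical $|\varphi|^4$ model [MPS] and for cluster sizes in percolation [BN]. For polymers, the best results I know of are these.

* For BP, Liu and Slade [LS] proved $\chi^{\mathbb T}\asymp V^{1/4}$ and $G^{\mathbb T}(x)\asymp\langle x\rangle^{2-d}+V^{-3/4}$ at $z=z_c-CV^{-1/2}$, with $C$ large. Liu [Li] proved the corresponding bounds for SAW.
* For weakly self-avoiding walk, Michta and Slade [MS] proved that the torus and $\mathbb Z^d$ partition functions are asymptotically equal when $n\ll\sqrt V$.

At and above $z_c$ these results give only lower bounds. Even the bound $\chi^{\mathbb T}\le C\sqrt V$ at one supercritical point of the window is posed as a conjecture in [MS].

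For lattice animals there is a further obstacle on $\mathbb Z^d$ itself. For lattice *trees*, Hara and Slade [HS92b] proved $a_n\sim Cn^{-5/2}z_c^{-n}$, and Derbez and Slade [DS] proved convergence to Aldous's integrated super-Brownian excursion (ISE). The same results are expected for animals (see [S99]). However, even their susceptibility was known only up to constants [HS90, LS].

### 1.3 New results

Section 3 constructs three constants $A,\alpha,\kappa\in(0,\infty)$.

* $A$ is the amplitude in $\chi(z)\sim A(1-z/z_c)^{-1/q}$.
* $\alpha$ is the limiting number of vertices per edge. It equals $1$ for walks and trees.
* Let $\mathcal P,\mathcal P'$ be the vertex sets of two independent infinite polymers, each seen from a typical vertex. Then
$$\kappa=\alpha^2\kappa_0,\qquad \kappa_0=\mathbb E\,\frac1{|\mathcal P\cap\mathcal P'|}.$$

Define
$$\mathcal I(s)=\frac1{\Gamma(1/q)}\int_0^\infty t^{1/q-1}e^{st-\kappa t^2/2}\,dt .$$

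**Theorem 1 (profile).** *Let $z=z_ce^{s/\sqrt V}$. For all three models, as $r\to\infty$, locally uniformly in $s\in\mathbb R$:*

*(a) $\chi^{\mathbb T}(z)\sim A\,\mathcal I(s)\,V^{1/(2q)}$;*

*(b) $G_z^{\mathbb T}(x)\sim G_{z_c}(x)+A\,\mathcal I(s)\,V^{1/(2q)-1}$, uniformly in $x\in\Lambda$;*

*(c) $G_z^{\mathbb T}(x)-G_{z_c}(x)\sim A\,\mathcal I(s)\,V^{1/(2q)-1}$, provided $|x|^{d-4}/V^{1-1/q}\to\infty$.*

The substitution $t=u^2/\sqrt{2\kappa}$ turns $\mathcal I(s)$ into a constant multiple of $\int_0^\infty u^{2/q-1}e^{-u^4/4+\sqrt{2/\kappa}\,su^2/2}\,du$. This is the conjectured profile: $I_0$ for BP and $I_1$ for SAW. Parts (a) and (b) are the conjecture as formulated in [LPS].

In [LS], statement (c) is conjectured for every $x$. Some restriction on $x$ is necessary, because for $x=0$ and $s<0$ the left side is not positive.

**Theorem 2 (birthday law).** *For all three models, if $n/\sqrt V\to t\in(0,\infty)$, then $a_n^{\mathbb T}/a_n\to e^{-\kappa t^2/2}$.*

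**Theorem 3 (lattice animals on $\mathbb Z^d$).**

*(a) $\chi(z)\sim A(1-z/z_c)^{-1/2}$ and*
$$a_n\sim\frac{A}{\alpha^2\sqrt\pi}\,n^{-5/2}z_c^{-n}.$$
*For a uniform $n$-edge animal, $\|\omega\|/n\to\alpha$ in probability.*

*(b) Let $\omega$ be a uniform $n$-edge animal containing $0$. There is $D_0>0$ such that the uniform probability measure on the vertices of $\omega/(D_0n^{1/4})$ converges in law to ISE.*

As explained in [LS], part (a) also upgrades their bounds on the correlation length of animals to an asymptotic formula.

### 1.4 Method

We mark $k$ random points of a polymer. The marks cut it into arms that are asymptotically independent, apart from local avoidance conditions where they meet. The displacement of each arm is almost uniform on the torus. After discarding a small fraction of the arms, the rest fall into small groups placed independently and uniformly. Collisions between groups are then asymptotically Poisson. Letting $k\to\infty$ inverts a Laplace transform, and a bootstrap controls large polymers above $z_c$. No new lace expansion is needed.

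Several ingredients have precedents.

* Tree diagrams with a vertex factor go back to Aizenman and Newman [AN]; see also [DS, BH, CCHS].
* Lemma 2 follows the lace-expansion construction of the infinite SAW [La, MaS].
* For SAW, the two-sided infinite walk and pattern theorems for it are due to Markering [Ma].
* The formula for $\kappa_0$ is an instance of Aldous's Poisson clumping heuristic [Al].
* Unwrapping torus polymers is taken from [LS].

## 2. Inputs

Until Section 6, $z=z_ce^{-1/N}$ with $N\to\infty$, and $G=G_z$, $\chi=\chi(z)$. Let $\mu(\gamma)=z^{|\gamma|}/\chi$. This law is invariant under exchanging the ends. We write $\equiv$ for congruence modulo $r$, and $\bar y\in\Lambda$ for the representative of $y$. Constants depend only on the model unless indicated.

We use three known facts.

**(I1)** We have $\chi\asymp N^{1/q}$ and
$$G_{z_c}(x)\asymp\langle x\rangle^{2-d},\qquad G(x)\le C\langle x\rangle^{2-d}e^{-c|x|/\sqrt\chi}.$$
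For SAW, also $a_n\sim Az_c^{-n}$. See [HS92a, H, Li] for SAW. For BP see [HS90, HHS] and Theorems 1.1–1.2 of [LS].

**(I2) The lace expansion converges absolutely at $z_c$.** Cut an arm at every edge whose removal separates its ends. The pieces are its *beads*; for SAW they are single vertices. A *string* is a sequence of beads joined by edges, with no avoidance imposed.

The lace expansion writes the indicator that the beads of a string are disjoint as a sum, over decompositions into consecutive *blocks* $\omega_i$, of $\prod_i\mathcal J(\omega_i)$. For SAW, blocks have at least one step and consecutive blocks share a vertex. For BP, consecutive blocks are joined by an edge. The input is
$$\sum_\omega|\mathcal J(\omega)|\,z_c^{|\omega|}<\infty,$$
where the sum is over blocks starting at $0$. This follows from the usual bound $\sum_{j,x}\Pi^{(j)}_{z_c}(x)<\infty$ [HS92a, HS90, HHS].

**(I3)** We have $F_z*G_z=H_z$, where the lace-expansion kernels $F_z,H_z$ are lattice-symmetric and left-continuous at $z_c$. Uniformly for $z$ near $z_c$,
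$$|F_z(x)|+|H_z(x)|\le C\langle x\rangle^{-d-2-\epsilon_0},$$
$$\hat F_z(\xi)-\hat F_z(0)\ge c|\xi|^2,\qquad \hat F_z(0)\ge0,\qquad\hat H_z(0)\ge c.$$
Here $\epsilon_0=2(d-4)$ for SAW [H], and $\epsilon_0=d-8$ for BP ([HHS]; [LS, §4.1]).

**Path inequality.** Suppose a BP contains edge-disjoint paths with prescribed endpoints. Assign its other edges, one at a time, to a piece that they touch. This splits it into one polymer per path. The total weight of such BP is therefore at most the corresponding product of two-point functions, coefficient by coefficient in $z$ [HS90, Lemma 2.1].

The same holds for a SAW cut at prescribed vertices, and on the torus. Any three vertices of a BP are joined by a tripod of edge-disjoint, possibly trivial, paths. Any four are joined by one of three H-shaped trees.

Put
$$\rho(y)=\mu(y\in\gamma),\qquad \tau(y)=\mu\big[\#\{a\in\gamma:a+y\in\gamma\}\big].$$
Let $\rho_K,\tau_K$ count only the cases where the two points are at graph distance more than $K$ in $\gamma$. With $z'=z_ce^{-1/(2N)}$, (I1) and the path inequality give
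$$\mu[e^{|\gamma|/(2N)}]\le C,\quad \max_y\mu(X=y)\le C/\chi,\quad \rho\le G^{*q},\quad \tau\le CN\,G_{z'}^{*q}.\tag{2.1}$$
For the last bound for BP, use $\tau(y)=\chi^{-1}\sum_{\omega\ni0,y}\|\omega\|^2z^{|\omega|}$ and $\|\omega\|z^{|\omega|}\le CN(z')^{|\omega|}$.

Since $d>4q$, we have $G_{z_c}^{*q}\in\ell^2$. The bounds on $\rho_K,\tau_K$ involve only the terms of degree more than $K$ in this power series. Dominated convergence gives
$$\|\rho\|_2+N^{-1}\|\tau\|_2\le C,\qquad \lim_{K\to\infty}\sup_N\big(\|\rho_K\|_2+N^{-1}\|\tau_K\|_2\big)=0.\tag{2.2}$$

**Lemma 1.** *(a) For $1\le j\le2q$ and $y\in\Lambda$, we have $\sum_{u\ne0}G^{*j}(y+ru)\le C\chi^j/V$. Hence, for all $y\in\mathbb Z^d$,*
$$\sum_uG^{*j}(y+ru)\le C\langle\bar y\rangle^{2j-d}+C\chi^j/V.$$
*(b) If $N\asymp\sqrt V$, then $r^2=o(\chi)$ and $\sum_{u\ne0}G(y+ru)\sim\chi/V$, uniformly in $y\in\Lambda$.*

*Proof.* (a) Since $2j<d$, (I1) gives $G^{*j}(y)\le C\langle y\rangle^{2j-d}e^{-c|y|/\sqrt\chi}$. Sum this bound.

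(b) The first claim follows from $d>4q$. The deconvolution theorem [LSd, Theorem 1.2] applies to $F_z$ by (I3), since $\epsilon_0>\max(0,(d-8)/2)$. It says that the convolution inverse of $F_z$ is a bounded multiple of a killed simple random walk Green function, plus $O(\langle y\rangle^{2-d-\epsilon})$ for some $\epsilon>0$, uniformly in $z$.

These Green functions have discrete gradient $O(\langle y\rangle^{1-d})$, uniformly in the killing rate. Convolving with $H_z$ gives, uniformly in $z$,
$$|G(y)-G(y')|=o(|y|^{2-d})\qquad\text{as }|y|\to\infty,\ |y-y'|=o(|y|).$$

Compare the sums in (b) for two points of $\Lambda$. By (I1), terms with $r|u|\notin[\epsilon\sqrt\chi,\sqrt\chi/\epsilon]$ contribute $O(\epsilon^2\chi/V)$. There are $O_\epsilon(\chi^{d/2}/V)$ other terms, and each changes by $o(\chi^{1-d/2})$. So the sum is constant in $y$ up to $o(\chi/V)$. Its total over $y\in\Lambda$ is $\chi-O(r^2)$. ∎

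## 3. Decomposition into arms

### 3.1 The ends of an arm

The *$K$-ball* at a vertex $a$ of a polymer is the union of its paths of length at most $K$ from $a$, translated by $-a$. Let $B^-,B^+$ be the $K$-balls at the ends of an arm. Let $n_B$ be the number of its vertices whose $K$-ball is $B$.

**Lemma 2.** *There is a law $\nu$ on infinite rooted polymers such that, for each $K$, the pair $(B^-,B^+)$ converges in law under $\mu$ to the $K$-balls of two independent samples of $\nu$. Moreover:*

*(a) The pair is asymptotically independent of $|\gamma|$ in total variation.*

*(b) If $N\asymp\sqrt V$, then $\bar X$ is asymptotically uniform and independent of the pair, in total variation.*

*(c) If $\xi\to0$, then $\mu[e^{i\xi\cdot X};B^-=B,B^+=B']=\nu(B)\nu(B')\mu[e^{i\xi\cdot X}]+o(1)$.*

*Proof.* The ball $B^-$ depends only on the first $K+1$ beads and the edges joining them. Likewise $B^+$ depends only on the last $K+1$. Apply (I2) to the two-point function $G^{B,B'}$ restricted to $B^-=B$, $B^+=B'$. In terms with more than $2K+2$ blocks, keep the first and last $K+1$ blocks and resum the middle ones. This gives
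$$G^{B,B'}=\eta_B*G*\eta'_{B'}+\eta''_{B,B'},\tag{3.1}$$
where the three kernels are power series that are absolutely summable, over both degree and position, at $z_c$.

Sum (3.1) over $x$ and divide by $\chi\to\infty$. The law of $(B^-,B^+)$ converges to a product measure. Its marginals agree by reversal and are consistent in $K$, which defines $\nu$.

Part (c) follows from the Fourier transform of (3.1). Part (b) follows from (3.1) because, by Lemma 1(b), $\bar X$ is asymptotically uniform in total variation. For SAW, (a) follows in the same way: by (I1), the law of $|\gamma|$ is asymptotically invariant under fixed shifts.

For BP, given the polymer up to translation, the ends are independent uniform vertices. Therefore
$$\mu\Big[\Big(\frac{n_B}{\|\gamma\|}-\nu(B)\Big)^2\Big]=\mu\big[(1_{B^-=B}-\nu(B))(1_{B^+=B}-\nu(B))\big]\to0.\tag{3.2}$$
This implies (a). ∎

For BP, define $\alpha^{-1}=\frac12\nu[\deg 0]$. By (3.2), $|\gamma|/\|\gamma\|\to\alpha^{-1}$ in probability. For SAW put $\alpha=1$.

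### 3.2 Junctions and shapes

A *cluster* of a BP is a 2-edge-connected component, possibly a single vertex. Contracting the clusters gives the *bridge tree*.

For BP, a *junction* consists of a polymer, called its *body*, three ordered vertices in one cluster of the body (repetitions allowed), and one extra edge out of each of these vertices. The far endpoints of the extra edges are its *ports*. For SAW, a junction is a single oriented edge, with two ports and an empty body. Junctions are taken up to translation.

Let $w(z)=\sum_Jz^{|J|}$, summed over junctions. Then $w:=w(z_c)<\infty$. To see this for BP, call the three vertices $0,x,y$. Take two edge-disjoint paths from $0$ to $x$. Then take two edge-disjoint paths from $y$ to $0$, stopped on first hitting the former pair. The path inequality gives
$$w\le C\,G_{z_c}^{*4}(0)\,\|G_{z_c}^{*2}\|_\infty<\infty.$$

A *$k$-marked arm* is an arm with $k$ labelled marks. The marks are vertices for BP and edges for SAW.

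A *shape* $\mathsf T$ is an abstract tree of the following kind. For BP, its internal vertices have degree three, and its leaves are labelled by the two ends and the $k$ marks. For SAW, it is a path between the ends, with $k$ internal vertices labelled by the marks in any order. A shape has $k$ internal vertices and $m$ edges, and there are $S_k$ shapes, where
$$m=qk+1,\qquad S_k=\prod_{i=0}^{k-1}(qi+1).$$

For each shape, fix an orientation of its edges and an order on the edges at each vertex. Assign a junction to each internal vertex and an arm $\gamma_e$, with displacement $X_e$, to each edge. Glue the arms to the ports. The arms and the junction bodies are the *parts*.

Let $\mathcal D$ be the event that the parts are vertex-disjoint. On $\mathcal D$ the result is a $k$-marked arm $\gamma$, and we call such marked arms *generic*.

A generic marked arm determines its decomposition. For SAW this is clear. For BP, consider the subtree of the bridge tree spanned by the ends and marks. Its branch points are exactly the distinguished clusters of the junctions.

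Let $Q=Q_{\mathsf T}$ be the product law under which the arms have law $\mu$ and the junctions have law $z^{|J|}/w(z)$. For a junction $j$, let $\mathcal D_{K,j}$ be the event that

* $j$ has at most $K$ edges, and
* its body and the $K$-balls of the arms at its ports are disjoint.

Put $\mathcal D_K=\bigcap_j\mathcal D_{K,j}$. Let $\delta$ be the probability of disjointness for a junction sampled at $z_c$, with independent $\nu$-polymers attached at its ports.

**Convention.** When $K$ is present, $o(1)$ means a quantity that vanishes as $N\to\infty$ and then $K\to\infty$, with $k$ fixed.

**Lemma 3.** *We have $Q(\mathcal D\,\triangle\,\mathcal D_K)=o(1)$. For any set $I$ of junctions, $Q(\bigcap_{j\in I}\mathcal D_{K,j})=\delta^{|I|}+o(1)$.*

*Proof.* The second claim holds because the $2m$ end balls are asymptotically independent and the junction law converges.

Call two parts *adjacent* if they are a junction and one of its arms, or two arms at one junction. The symmetric difference is covered by the following *bad events*:

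1. A given junction has more than $K$ edges.
2. Two given adjacent parts meet at a vertex outside one of the relevant $K$-balls.
3. Two given non-adjacent parts meet.

The first has probability $o(1)$ because $w<\infty$. For two arms, the second has probability at most $2\|\rho_K\|_2\|\rho\|_2$. For an arm and a junction $J$, it has probability at most $Q[1\wedge\|J\|\,\|\rho_K\|_\infty]$. Both are $o(1)$ by (2.2).

In the third case, let $y$ be the offset between the near ends of the two parts. It is independent of both parts. It includes the displacement of another arm, so $|y|\to\infty$ in probability by (2.1). Two arms with offset $y$ meet with probability at most $G_{z_c}^{*2q}(y)\to0$. Junctions are tight, so the other cases follow in the same way. ∎

### 3.3 Consequences

Let $\mathbb P_k$ be the law of an arm sampled from $\mu$ biased by $|\gamma|^k$, with $k$ independent uniform marks. Let $\mathsf g_a(t)=t^{a-1}e^{-t}1_{t>0}/\Gamma(a)$ be the Gamma density.

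For BP put $\bar\nu=\nu$. For SAW, let $\bar\nu$ be the law of two independent $\nu$-walks joined by a uniform step, conditioned to be disjoint, and rooted at the start of that step. The polymers $\mathcal P,\mathcal P'$ of Section 1.3 have law $\bar\nu$.

**Proposition 4.** *(a) We have $\delta>0$ and $\chi\sim AN^{1/q}$, where $A^q=\alpha/(qw\delta)$. Under $\mu$, the variable $|\gamma|/N$ converges in law, with all moments, to $\mathsf g_{1/q}$.*

*(b) On generic marked arms of shape $\mathsf T$,*
$$d\mathbb P_k=(1+o(1))\,S_k^{-1}\delta^{-k}\,R\,1_{\mathcal D}\,dQ_{\mathsf T}.\tag{3.3}$$
*Here $R=1$ for SAW and $R=(\alpha|\gamma|/\|\gamma\|)^k$ for BP. The factor $R$ is bounded and tends to $1$ in probability. In particular, $\mathbb P_k(\text{generic})\to1$.*

*(c) We have $\mu[(n_B-\bar\nu(B)\|\gamma\|)^2]=o(N^2)$ for each $B$. Also $\kappa_0>0$.*

*Proof.* (a) Take $k=1$. For SAW every marked arm is generic.

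For BP, consider the median, in the bridge tree, of the two ends and the mark. For each of these three points outside the median cluster, cut the first bridge leading towards it. If three bridges are cut, the marked arm is generic. Otherwise we get a junction body and at most two arms. So
$$\text{non-generic weight}\le C\,w(z)\,z^{-3}(1+z)^2\chi(z)^2,\quad\text{coefficientwise}.\tag{3.4}$$

The total weight of 1-marked arms is $\alpha z\chi'+o(N\chi)$, by (2.1) and (3.2). Lemma 3 now gives
$$\alpha z\chi'=(w\delta+o(1))\chi^{q+1}.$$
Integration yields $N\chi^{-q}\to qw\delta/\alpha$, and (I1) forces $\delta>0$. It follows that $\mu[e^{-\lambda|\gamma|/N}]\to(1+\lambda)^{-1/q}$. Moments converge by (2.1).

(b) The normalising constant of $\mathbb P_k$ is $\chi\,\mu[|\gamma|^k]\sim\chi S_k(N/q)^k$. That of $Q$ is $w(z)^k\chi^m\sim\chi\,(\alpha N/(q\delta))^k$. Taking the ratio gives (3.3). The statement about $R$ follows from (3.2), applied to each arm.

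(c) For BP, use (3.2) and (2.1). For SAW, expand the square as a sum over pairs of marked edges, using their initial vertices. By (b) with $k=2$ and Lemmas 2–3, the balls at these two vertices are asymptotically independent, each with law $\bar\nu$. This gives the estimate.

By (2.1) it follows that $\bar\nu(y\in\mathcal P)\le CG^{*q}_{z_c}(y)$, which is square summable. So $\mathcal P\cap\mathcal P'$ is almost surely finite, and $\kappa_0>0$. ∎

## 4. Polymers of fixed size

Write $\chi(z)=\sum_jb_j(z/z_c)^j$, and let $f$ be the law of $|\gamma|$ under $\mu$. Let $\bar f$ be the negative binomial law with generating function
$$\Big(\frac{1-e^{-1/N}}{1-e^{-1/N}\zeta}\Big)^{1/q}.$$
By Stirling's formula, $N\bar f^{*3}(n)=\mathsf g_{3/q}(n/N)+o(1)$ uniformly in $n$.

**Lemma 5.** *The characteristic functions satisfy $\sup_\theta|\hat f(\theta)-\hat{\bar f}(\theta)|\to0$.*

*Proof.* For SAW this follows from (I1). For BP, Proposition 4(a) handles bounded $N|\theta|$. It remains to show that $\hat f(\theta)\to0$ when $N|\theta|\to\infty$ with $|\theta|\le\pi$.

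Fix $\theta$ and use $\log\chi$ as time. Direct differentiation gives
$$\frac{d\hat f(\theta)}{d\log\chi}=\mathbb E_1[e^{i\theta|\gamma|}]-\hat f(\theta).$$
By (3.3) and Lemmas 2(a) and 3, up to total variation $o(1)$, the three arm sizes under $\mathbb P_1$ are independent with law $f$, and independent of the junction. So $u=|\hat f(\theta)|$ satisfies
$$\frac{du}{d\log\chi}\le u^3-u+o(1),$$
uniformly in $\theta$.

Consequently, for each $u_0<1$ and $\epsilon>0$ there are $N_0,T$ with the following property. If $u\le u_0$ at some $N'\ge N_0$, then $u\le\epsilon$ for all $N\ge TN'$.

For small $|\theta|$, take $N'=1/|\theta|$, where $u\to2^{-1/4}<0.9$. For $|\theta|$ bounded below, note that adding an edge in direction $(1,0,\dots,0)$ at the lexicographically last vertex is an injection on arms. Hence $f(j+1)\ge cf(j)$. So $f$ dominates $c\,f*\mathrm{Bernoulli}(\frac12)$, and $u\le1-c+c|\cos(\theta/2)|$ for all $N\ge1$. In this case take $N'=N_0$. ∎

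Put $\beta_N=\max_{j\le N}\sqrt{j+1}\,b_j\ge1$ for BP, and $\beta_N=1$ for SAW.

**Lemma 6.** *The following hold uniformly in $n\le N$.*

*(a) If $m\ge3$ and an event $\mathcal B$ does not depend on one of the arms, then*
$$Q(\mathcal B,\ |\gamma|=n)\le C\beta_NN^{-1}\sqrt{Q(\mathcal B)+1/N}.$$
*Here $|\gamma|$ is the total number of edges in the arms and junctions.*

*(b) Let $f_i(j)=\mu(|\gamma|=j,B^-=B_i,B^+=B_i')$ and $c_i=\nu(B_i)\nu(B_i')$. Then*
$$f_1*f_2*f_3(n)=c_1c_2c_3\,\bar f^{*3}(n)+o(\beta_N/N).$$

*Proof.* Let $f^+=f+\bar f$. By (I1), $\sum_{i\le j}b_i\le C(j+1)^{1/q}$. So for $j\le N$ and $\epsilon\ge1/N$,
$$f^+(j)\le\frac{C\beta_N}{\sqrt{N(j+1)}},\qquad\sum_{i\le\epsilon N}f^+(i)\le C\sqrt\epsilon,\qquad f^+*f^+(j)\le\frac{C\beta_N}N.\tag{4.1}$$
The third bound follows from the first two.

(a) If the free arm has size at least $\epsilon N$, apply the first bound to it. Otherwise apply the second bound to it and the third bound to two other arms. The total is at most $C\beta_NN^{-1}(Q(\mathcal B)\epsilon^{-1/2}+\epsilon^{1/2})$. Take $\epsilon=Q(\mathcal B)+1/N$.

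(b) The difference telescopes into three terms $v_0*v_1*v_2$ with $|v_i|\le f^+$. In each, $\|\hat v_0\|_\infty\to0$ by Lemmas 2(a) and 5. Arguments of $v_1$ or $v_2$ below $\epsilon N$ contribute at most $C\sqrt\epsilon\,\beta_N/N$. After restricting $v_1,v_2$ to $[\epsilon N,N]$, Parseval's identity bounds the rest by
$$\|\hat v_0\|_\infty\|v_1\|_2\|v_2\|_2\le C\|\hat v_0\|_\infty\,\frac{\beta_N}{N\sqrt\epsilon}.$$
Let $N\to\infty$ and then $\epsilon\to0$. ∎

**Proof of Theorem 3(a).** The argument covers trees as well. Take $N=n$, $k=1$ and $0\le j\le3$. Sum over 1-marked arms with $n$ edges, with a factor $\frac12\deg$ at $3-j$ of the three distinguished vertices. The total weight is
$$z^n\sum_\omega\|\omega\|^jn^{3-j},$$
where the sum is over $n$-edge polymers up to translation.

By (3.4) and (4.1), non-generic arms contribute $O(\beta_n)$. For generic arms, replace $\mathcal D$ by $\mathcal D_K$, and compute each degree inside its own arm. This changes nothing outside the bad events of Lemma 3 and the events $\{X_e=0\}$. Each of these has probability $o(1)$ and does not depend on one of the three arms. By Lemma 6, the generic weight is
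$$w(z)\chi^3\big(\delta\alpha^{j-3}\bar f^{*3}(n)+o(\beta_n/n)\big).$$
Since $w\delta\chi^2\sim\alpha n/2$, we obtain
$$n^{5/2}z_c^n\sum_\omega(\|\omega\|/n)^j=\alpha^{j-2}A/\sqrt\pi+o(\beta_n).$$

For $j=2$ the left side is $\sqrt n\,b_n$. Hence $\beta_n$ is bounded and $b_n\sim A/\sqrt{\pi n}$. The case $j=0$ gives the formula for $a_n$. The cases $j=1,2$ then give $\|\omega\|/n\to\alpha$. The formula for $\chi$ is Proposition 4(a). ∎

Now fix $k\ge3$. In a generic marked arm, call three arms *terminal*: for BP those leading to the last three marks, and for SAW the last three along the walk. Let $\gamma^-$ consist of the shape, the junctions and the non-terminal arms.

**Lemma 7.** *Let $\Phi_N$ be functions of $\gamma^-$ with $|\Phi_N|\le1$. On compact subsets of $(0,\infty)$, the functions*
$$t\mapsto\mathbb E_k\big[\Phi_N;\text{generic}\ \big|\ |\gamma|=\lfloor tN\rfloor\big]$$
*are asymptotically equicontinuous. Also $\mathbb P_k(\text{generic}\mid|\gamma|=n)\to1$ as $n\to\infty$.*

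*Proof.* The conditional law does not depend on $z$. After rescaling $N$ we may therefore assume $\epsilon N\le n\le N$.

In (3.3), on $\{|\gamma|=n\}$, replace $R$ by $1$ and $\mathcal D$ by $\mathcal D_K$. By Lemma 6(a) this costs $o(1/N)$, because each exceptional event is independent of some arm. There is one exception: for SAW, the event that the first and last arms meet. There, cut the last arm at the meeting point. The path inequality leaves a free walk, whose length has atoms at most $C/N$. The cost is at most $CN^{-1}Q[G^{*2}(y)]=o(1/N)$, where $y$ is the offset.

Now condition on $\gamma^-$ and apply Lemma 6(b) to the terminal arms:
$$N\,Q[\Phi_N;\mathcal D_K,|\gamma|=n]=Q\Big[\Phi_N\,\Theta\;\mathsf g_{3/q}\Big(\frac{n-|\gamma^-|}N\Big)\Big]+o(1).$$
Here $\Theta\in[0,1]$ is the probability of $\mathcal D_K$ when the end balls of the terminal arms are sampled independently from $\nu$. Since $\mathsf g_{3/q}$ is uniformly continuous on $\mathbb R$, the right side is equicontinuous in $n/N$.

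For $\Phi_N=1$ it equals $\delta^k\mathsf g_{m/q}(n/N)+o(1)$, by Lemma 2(a). The asymptotics of $b_n$ give $N\mathbb P_k(|\gamma|=n)=\mathsf g_{m/q}(n/N)+o(1)$. Both claims follow. ∎

**Proof of Theorem 3(b).** It suffices to prove convergence of all moment measures. By [DS], the $(k+1)$-st moment measure of ISE has characteristic function
$$\sum_{\mathsf T}\int_{[0,\infty)^m}\Big(\sum_e u_e\Big)e^{-(\sum_eu_e)^2/2}\prod_ee^{-|\xi_e|^2u_e/2}\,du.\tag{4.2}$$
Here frequencies $\xi_0,\dots,\xi_k$ sit at the leaves other than the first end. The vector $\xi_e$ is the sum of those separated from that end by $e$.

Let $x_0=X$, let $x_1,\dots,x_k$ be the marks, and put
$$\phi_N(t)=\mathbb E_k\Big[\exp\Big(iN^{-1/4}\sum_j\xi_j\cdot x_j\Big)\ \Big|\ |\gamma|=\lfloor tN\rfloor\Big].$$
The polymer here is biased by $\|\omega\|$, which is immaterial by part (a). Lemma 7, with three extra marks, shows that $\phi_N$ is asymptotically equicontinuous. Let $\phi$ be a subsequential limit.

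By (I3), $1/\hat G_z(\xi)\sim1/\chi+c|\xi|^2$ as $\xi\to0$ and $z\uparrow z_c$, for some $c>0$. Put $D=cA$. Applying (3.3) and Lemmas 2(c) and 3 at $z=z_ce^{-\lambda/N}$ gives
$$\int_0^\infty\phi(t)\frac{t^{m/2-1}}{\Gamma(m/2)}e^{-\lambda t}\,dt=\frac1{S_k}\sum_{\mathsf T}\prod_e\frac1{\sqrt\lambda+D|\xi_e|^2}.$$
Write each factor as $\int_0^\infty e^{-v(\sqrt\lambda+D|\xi_e|^2)}dv$, and invert using
$$e^{-v\sqrt\lambda}=\int_0^\infty\frac{v\,e^{-v^2/(4t)}}{2\sqrt\pi\,t^{3/2}}\,e^{-\lambda t}\,dt .$$
Since $\Gamma(m/2)=\sqrt\pi S_k2^{-k}$, the value $\phi(1)$ is (4.2) with frequencies $D_0\xi_j$, where $D_0^2=2\sqrt2D$. ∎

## 5. Collisions on the torus

Throughout this section $N\asymp\sqrt V$. Let $\mathsf{Inj}$ be the event that a polymer in $\mathbb Z^d$ has no two distinct congruent vertices.

**Lemma 8.** *Let $\gamma,\gamma'$ be independent with law $\mu$. Let $\Delta=\{\overline{a-a'}:a\in\gamma,\ a'\in\gamma'\}$. Then*
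$$\mathbb E\,\big|\,|\Delta|-\kappa_0\|\gamma\|\|\gamma'\|\,\big|\le CN^4/V+o(N^2).$$

*Proof.* Let $M(a,a')$ be the number of pairs $(b,b')\in\gamma\times\gamma'$ with $b-a\equiv b'-a'$. Then $|\Delta|=\sum_{a,a'}1/M(a,a')$.

Let $M_K(a,a')$ be the number of vertices common to the $K$-balls at $a$ and $a'$. Since $1\le M_K\le M$, we have $0\le1/M_K-1/M\le M-M_K$. By (2.1), (2.2) and Lemma 1(a),
$$\mathbb E\sum_{a,a'}(M-M_K)\le\sum_{u\ne0}\tau*\tau(ru)+2\|\tau\|_2\|\tau_K\|_2\le CN^4/V+o(N^2).$$
Finally, $\sum_{a,a'}1/M_K=\sum_{B,B'}n_B(\gamma)n_{B'}(\gamma')/|B\cap B'|$, where $|B\cap B'|$ counts vertices. Apply Proposition 4(c) and let $K\to\infty$. ∎

The next result is the core of the paper. The *backbone* of a shape is the path between its two ends. Fix $t>0$, $k\ge2$, and a shape whose backbone has at least three arms. Take
$$N=qt\sqrt V/m,$$
and take $x=x_r\in\Lambda$ with $|x|\to\infty$. With $X$ the displacement between the two ends, define the pinned measure
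$$\tilde Q=V\cdot Q(\ \cdot\ ;\ X\equiv x,\ X_e\notin\Lambda\text{ for every arm }e).$$

**Proposition 9.** *As $r\to\infty$, we have $\tilde Q(\mathcal D)\to\delta^k$, $\tilde Q(X=x)\to0$, and $R\to1$ in $\tilde Q$-measure. Moreover,*
$$\limsup_{r\to\infty}\big|\delta^{-k}\tilde Q(\mathcal D\cap\mathsf{Inj})-e^{-\kappa t^2/2}\big|\le\epsilon_k(t),$$
*where $\epsilon_k(t)\to0$ as $k\to\infty$, uniformly in the shape.*

*Proof.* Constants below do not depend on $k$.

**Step 1: removing the pin.** For a backbone arm $h$, let $\mathsf T_h$ be the tree obtained by deleting $h$ and joining the two ends with a rigid link of displacement $x$. On $\{X\equiv x\}$, the relative positions modulo $r$ of all other parts can be computed by gluing along $\mathsf T_h$. This does not involve $\gamma_h$.

Given the other parts, the pin prescribes $\bar X_h$. So Lemma 1(b) gives
$$\tilde Q[\Phi]\le(1+o(1))\,Q[\Phi]\qquad\text{if $\Phi\ge0$ does not depend on }\gamma_h.\tag{5.1}$$

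More precisely, the joint law of the other parts and the two end balls of $h$ satisfies
$$\|\text{law under }\tilde Q-\text{law under }Q\|_{\rm TV}\to0.\tag{5.2}$$
Indeed, by Lemma 2(b), the difference
$$V\mu(X\equiv y,\ X\notin\Lambda,\ B^-=B,\ B^+=B')-\nu(B)\nu(B')$$
tends to zero in absolute mean over $y\in\Lambda$. The prescribed value $y$ includes the displacement of another backbone arm, also restricted to lie outside $\Lambda$. So each value of $y$ has weight at most $(1+o(1))/V$, and (5.2) follows.

In particular $\tilde Q(\mathcal D_K)=\delta^k+o(1)$. Applying (5.1) to one part at a time gives $R\to1$. By (I1),
$$V\max_{y\notin\Lambda}\mu(X=y)\le Cr^2/\chi\to0,\tag{5.3}$$
so $\tilde Q(X=x)\to0$.

**Step 2: intersections in $\mathbb Z^d$.** For distinct parts $e,e'$, choose a backbone arm $h\ne e,e'$. Let $Z_{ee'}$ count congruent pairs of vertices from $e$ and $e'$, glued along $\mathsf T_h$. Let $y$ be the offset between their near ends.

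If both parts are arms, (2.1) and Lemma 1(a) give
$$Q[Z_{ee'}\mid\text{other parts}]\le\sum_uG^{*2q}(y+ru)\le CN^2/V+C\langle\bar y\rangle^{4q-d}.\tag{5.4}$$
If one or both are junctions with at most $K$ edges, the bound is $C_K(N/V+\langle\bar y\rangle^{2q-d})$.

We claim that
$$\tilde Q(\mathcal D\,\triangle\,\mathcal D_K)=o(1).\tag{5.5}$$
By (5.1) we may assume that all junctions have at most $K$ edges. Consider a bad event of Lemma 3 concerning $e,e'$. If $h$ does not lie between them in $\mathsf T$, use (5.1).

Otherwise, condition on all parts except $h$. If $X\equiv x$ and $e,e'$ meet in $\mathbb Z^d$, the meeting pair is one of those counted by $Z_{ee'}$, and it determines $X_h$. By (5.3) and (5.4), this has $\tilde Q$-measure $o(1)$. This proves (5.5), and hence $\tilde Q(\mathcal D)\to\delta^k$.

**Step 3: one pair of parts.** Let $\mathcal C_{ee'}$ be the event that $e$ and $e'$ contain distinct congruent vertices. We allow $e=e'$. We claim that
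$$\tilde Q(\mathcal D\cap\mathcal C_{ee'})\le C\delta^kN^2/V+o(1),\tag{5.6}$$
and that the left side is $o(1)$ if $e$ or $e'$ is a junction.

By (5.5) we may impose $\mathcal D_K$. Keep the size bounds on all junctions. Keep the avoidance conditions only at junctions not involving $e,e',h$. At most six junctions are lost, so the retained conditions have probability at most $\delta^{k-6}+o(1)$. Now apply (5.1) and condition on the parts other than $e,e'$. There are three cases.

* *The parts are distinct and not adjacent.* The path between them in $\mathsf T_h$ either contains another arm or consists of the link alone. In both cases $|\bar y|\to\infty$ in probability, and (5.4) applies.
* *The parts are adjacent.* Then $y\in\Lambda$ and only the terms $u\ne0$ in (5.4) contribute. Their sum is at most $CN^2/V$.
* *The parts are the same arm.* The expected number of congruent pairs is $\sum_{u\ne0}\tau(ru)\le CN^2/V$.

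If a junction is involved, use the bound stated after (5.4), and $N/V\to0$. This proves the claim.

**Step 4: independent groups.** Fix an integer $\ell\ge2$ and root $\mathsf T$ at an end. Some residue class of depths modulo $\ell$ contains at most $m/\ell$ arms. Call these arms, together with one backbone arm $h$, the *spacers*.

Delete the spacers from $\mathsf T_h$. The components that contain an arm are the *groups*. Each has at most $2^{\ell+1}$ arms. Let $W_i\subset\mathbb T$ be the projection of the arms in group $i$.

Call a pair of arms *separated* if they lie in different groups. At most $m(m/\ell+1+2^{\ell+1})$ pairs are not separated. Put $\epsilon=t^2(1/\ell+2^\ell/m)$. By (5.5) and (5.6),
$$\tilde Q(\mathcal D\cap\mathsf{Inj})=\tilde Q(\mathcal D_K,\ \text{the $W_i$ are disjoint})+O(\delta^k\epsilon)+o(1).$$

Apply (5.2), and then Lemma 2(b) to each spacer other than $h$. At cost $o(1)$, their displacements modulo $r$ become independent and uniform. They also become independent of all end balls and of all non-spacer parts. Since $\mathsf T_h$ is a tree, the groups then have the relative positions of independent uniform translates.

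Let $P_0$ be the probability, given the sets $W_i$, that independent uniform translates of them are disjoint. With $\hat{\mathbb E}=Q[\,\cdot\mid\mathcal D_K]$, we have shown that
$$\delta^{-k}\tilde Q(\mathcal D\cap\mathsf{Inj})=\hat{\mathbb E}P_0+O(\epsilon)+o(1).\tag{5.7}$$

If $\Phi\ge0$ depends on at most $j$ parts, drop the at most $2j$ junction conditions involving them. Lemma 3 then gives
$$\hat{\mathbb E}\Phi\le(\delta^{-2j}+o(1))\,Q[\Phi].\tag{5.8}$$

**Step 5: Poisson approximation.** The translates of $W_i$ and $W_j$ meet with probability $p_{ij}=|W_i-W_j|/V$. These events are pairwise independent. Each is also independent of the whole family of events indexed by pairs disjoint from $\{i,j\}$.

Put $\lambda=\sum_{i<j}p_{ij}$. The Chen–Stein bound [AGG, Theorem 1] gives
$$|P_0-e^{-\lambda}|\le2\sum_i\Big(\sum_{j\ne i}p_{ij}\Big)^2.$$
Since $p_{ij}\le|W_i||W_j|/V$, (5.8) and (2.1) yield
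$$\hat{\mathbb E}|P_0-e^{-\lambda}|\le C_\ell\,m^3N^4/V^2\le C_\ell\,t^4/m.\tag{5.9}$$

**Step 6: the Poisson parameter.** The set $W_i-W_j$ is the union of the difference sets $\Delta_{ee'}$, over arms $e$ of group $i$ and $e'$ of group $j$. We bound the overlap of two such sets, $\Delta_{e_1e_1'}$ and $\Delta_{e_2e_2'}$. By symmetry assume $e_1\ne e_2$.

For each pair of torus points $b_1\in\gamma_{e_1'}$ and $b_2\in\gamma_{e_2'}$, count the pairs $a_1\in\gamma_{e_1}$, $a_2\in\gamma_{e_2}$ with $a_1-a_2\equiv b_1-b_2$. Condition on all parts except $e_1,e_2$, and use (5.4) with the offset shifted by $b_1-b_2$. The sum of $\langle\cdot\rangle^{4q-d}$ over any $n$ distinct points of $\Lambda$ is at most $Cn^{4q/d}$. Hence
$$Q\big[|\Delta_{e_1e_1'}\cap\Delta_{e_2e_2'}|\big]\le CN^4/V+CN^{1+4q/d}=CN^4/V+o(N^2).$$

By Bonferroni's inequality, Lemma 8 and (5.8), $\lambda$ differs from
$$\frac{\kappa_0}V\sum_{\{e,e'\}\text{ separated}}\|\gamma_e\|\|\gamma_{e'}\|$$
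by at most $C_\ell t^4/m^2+o(1)$ in $\hat{\mathbb E}$-mean. Restoring the other pairs costs $O(\epsilon)$, by (5.8) with $j=2$. So
$$\hat{\mathbb E}\Big|\lambda-\frac{\kappa_0}{2V}\Big(\sum_e\|\gamma_e\|\Big)^2\Big|\le C\epsilon+C_\ell t^4/m^2+o(1).$$

By Lemma 2(a) and Proposition 4, under $\hat{\mathbb E}$ the variable $\sum_e\|\gamma_e\|/(\alpha\sqrt V)$ converges to a Gamma variable with mean $t$ and variance $qt^2/m$. With (5.7) and (5.9), the limsup in the proposition is at most $C_t/\ell+C_{t,\ell}/\sqrt m$. Let $k\to\infty$ and then $\ell\to\infty$. ∎

We now remove the marks. Put $\Xi=V^{1/(2q)}$. For $x\in\Lambda$, define a measure on $[0,\infty)$ by
$$\sigma_{r,x}(\,\cdot\,)=\frac V{A\Xi}\sum_{\gamma:\,X\equiv x,\ X\ne x}z_c^{|\gamma|}\,1\{|\gamma|/\sqrt V\in\cdot\,\}.$$
Let $\sigma^{\mathsf{Inj}}_{r,x}$ be the same sum restricted to $\mathsf{Inj}$. Let $\sigma(dt)=t^{1/q-1}dt/\Gamma(1/q)$.

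**Proposition 10.** *Along any sequence $x=x_r\in\Lambda$, we have $\sigma_{r,x}\to\sigma$ vaguely on $[0,\infty)$. If $|x|\to\infty$, then $\sigma^{\mathsf{Inj}}_{r,x}\to e^{-\kappa t^2/2}\sigma(dt)$.*

*Proof.* By Lemma 1(b) and Proposition 4(a), the Laplace transform of $\sigma_{r,x}$ tends to $\lambda^{-1/q}$ for every $\lambda>0$. This proves the first claim. Every subsequential limit of $\sigma^{\mathsf{Inj}}_{r,x}$ therefore has the form $\phi\,\sigma$ with $0\le\phi\le1$.

Fix $t,k$ and take $N=qt\sqrt V/m$. Let $Y=V1\{X\equiv x,\ X\ne x\}$. Along the subsequence,
$$\mathbb E_kY\to1,\qquad\mathbb E_k[Y;\mathsf{Inj}]\to\int\phi(qtu/m)\,\mathsf g_{m/q}(u)\,du.\tag{5.10}$$

Let $\mathcal G$ be the event that the marked arm is generic, its backbone has at least three arms, and every $X_e\notin\Lambda$. The fraction of shapes with a shorter backbone is $0$ for SAW and $S_{k-1}/S_k\le1/k$ for BP.

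By (3.3) and Proposition 9, $\liminf\mathbb E_k[Y;\mathcal G]\ge1-1/k$. Since $\mathbb E_kY\to1$, it follows that $\limsup\mathbb E_k[Y;\mathcal G^c]\le1/k$. Proposition 9 now shows that the integral in (5.10) is within $\epsilon_k(t)+2/k$ of $e^{-\kappa t^2/2}$.

As $k\to\infty$, this integral tends to $\phi(t)$ at every Lebesgue point of $\phi$. So $\phi(t)=e^{-\kappa t^2/2}$ almost everywhere. ∎

## 6. Proofs of Theorems 1 and 2

Put $z_0=z_ce^{-1/\sqrt V}$. In this section $G$ and $\chi\asymp\Xi$ are evaluated at $z_0$. For $x\in\Lambda$ let
$$U(x)=\langle x\rangle^{2-d}+\Xi/V,\qquad E(x)=\Xi^{-1}\langle x\rangle^{4-d}.$$
Since $r^2=o(\Xi)$, we have $E(x)=o(\langle x\rangle^{2-d})$ uniformly in $x\in\Lambda$.

A cycle on the torus *winds* if its steps have nonzero sum in $\mathbb Z^d$. Projection is a bijection from arms in $\mathbb Z^d$ satisfying $\mathsf{Inj}$ to torus arms with no winding cycle. Winding cycles occur only for animals.

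### 6.1 Polymers with at most $M\sqrt V$ edges

Fix $s$ and $M$, and let $z=z_ce^{s/\sqrt V}$. For $n\le M\sqrt V$,
$$z^n\le C_{M,s}\,z_0^n.$$
For all $n$,
$$\big|z^n1_{n\le M\sqrt V}-z_c^n\big|\le C_{M,s}(z_c^n-z_0^n).$$
Let $G^{\mathbb T}_{z,\le M}(x)$ be the contribution to $G_z^{\mathbb T}(x)$ of polymers with at most $M\sqrt V$ edges. It has three pieces.

**Arms whose lift ends at $x$.** We show that these contribute $G_{z_c}(x)+O_{M,s}(E(x))$. By the two inequalities above, it suffices to bound $G_{z_c}(x)-G(x)$ and the $z_0$-weight of arms to $x$ that violate $\mathsf{Inj}$.

The path inequality gives $z\partial_zG_z\le C\chi(z)^{q-1}G_z*G_z$. Integrating from $z_0$ to $z_c$ gives $G_{z_c}(x)-G(x)\le CE(x)$.

For SAW, the weight violating $\mathsf{Inj}$ is at most
$$\sum_{u\ne0}G(ru)\,G^{*2}(x-ru)\le C\frac\Xi V\langle x\rangle^{4-d}=CE(x).$$
For BP, joining $0$, $x$ and the two congruent vertices gives the bound
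$$\chi\,G^{*2}(x)\sum_{u\ne0}G^{*2}(ru)+2\sum_vG^{*2}(x-v)\,G(v)\sum_{u\ne0}G^{*2}(v+ru).$$
By Lemma 1(a), the last sum is at most $C\Xi^2/V+C1_{v\notin\Lambda}\langle\bar v\rangle^{4-d}$. In the term with $v\notin\Lambda$, use $G^{*2}(x-v)\le C\langle\overline{x-v}\rangle^{4-d}$, and then sum $G(v)$ over each residue class. The total is at most
$$\frac CV\big(\Xi^3\langle x\rangle^{4-d}+\Xi^2\langle x\rangle^{6-d}+\Xi\langle x\rangle^{8-d}\big)\le CE(x),$$
because $V=\Xi^4$ and $|x|^2\le C\Xi$.

**Arms whose lift ends elsewhere.** These contribute
$$\frac{A\Xi}V\int_{[0,M]}e^{st}\,\sigma_{r,x}^{\mathsf{Inj}}(dt).$$

**Animals with a winding cycle.** The torus animals containing a self-avoiding path from $0$ whose steps sum to $y\in\mathbb Z^d$ have weight at most $G(y)$. To see this, extend the path to a spanning tree and lift the tree. Then lift each remaining edge from one of its endpoints. Projection recovers the animal.

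Let $\bar G$ be the periodisation of $G$, and let $\star$ denote torus convolution. Put
$$\Psi(y)=\sum_{\substack{y_1\ne y_2\\ y_1\equiv y_2\equiv y}}G(y_1)G(y_2)\le C\frac\Xi V\,\bar G(y).$$

Choose a connected spanning subgraph whose only cycle is a winding cycle. The paths from $0$ and $x$ reach this cycle either at different vertices or at the same vertex. In the first case cut the cycle at those two vertices. In the second, cut it at that vertex and at a neighbour. The path inequality bounds the weight by
$$\bar G\star\Psi\star\bar G(x)+\chi\;\bar G\star\bar G(x)\sum_{y\sim0}\Psi(y).\tag{6.1}$$
By Lemma 1(a), this is at most $CE(x)+C/V$.

Let $\mathcal I_M(s)$ be the integral $\mathcal I(s)$ restricted to $t\le M$. Adding the three pieces and using Proposition 10,
$$G^{\mathbb T}_{z,\le M}(x)=G_{z_c}(x)+\frac{A\Xi}V\big(\mathcal I_M(s)+\epsilon_{r,x}\big)+O_{M,s}(E(x)).\tag{6.2}$$
For fixed $M,s$, the error $\epsilon_{r,x}$ is bounded and tends to $0$ as $|x|\to\infty$. Both error terms in (6.2) are therefore $o(U(x))$, uniformly in $x$.

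### 6.2 Large polymers, and proof of Theorem 1

For $0\le\zeta\le z$, put $Y(\zeta)=\max_xG^{\mathbb T}_\zeta(x)/U(x)$. This is continuous in $\zeta$, and $Y(0)\le1$. We have
$$\sum_{x\in\Lambda}U(x)\le C\Xi,\qquad U\star U\le C\Xi\,(E+\Xi/V).$$
The path inequality on the torus gives $\zeta\partial_\zeta G^{\mathbb T}_\zeta\le C(\chi^{\mathbb T})^{q-1}G_\zeta^{\mathbb T}\star G^{\mathbb T}_\zeta$. Since $\sqrt V=\Xi^q$,
$$G^{\mathbb T}_\zeta(x)-G^{\mathbb T}_{\zeta,\le M}(x)\le\frac{\zeta\partial_\zeta G_\zeta^{\mathbb T}(x)}{M\sqrt V}\le\frac{C\,Y(\zeta)^{q+1}}M\Big(E(x)+\frac\Xi V\Big).\tag{6.3}$$

By (6.2) and $\mathcal I_M\le\mathcal I$, there is $Y_0=Y_0(s)\ge1$, *independent of $M$*, such that $G^{\mathbb T}_{z,\le M}\le Y_0U$ for $r\ge r_0(M,s)$. Hence
$$Y(\zeta)\le Y_0+C\,Y(\zeta)^{q+1}/M\qquad(0\le\zeta\le z).$$
For $M$ large this excludes the value $Y(\zeta)=2Y_0$. By continuity, $Y(z)<2Y_0$.

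Insert this in (6.3) and add (6.2). Letting $r\to\infty$ and then $M\to\infty$ gives (b). It also gives (c), whose hypothesis says exactly that $E(x)=o(\Xi/V)$. Summing (b) over $x$ gives (a), since $\sum_{x\in\Lambda}G_{z_c}(x)=O(r^2)=o(\Xi)$. Local uniformity in $s$ follows from monotonicity in $z$ and continuity of $\mathcal I$. ∎

### 6.3 Proof of Theorem 2

Let $n/\sqrt V$ range over a compact subset of $(0,\infty)$, and put $\pi_n=\mu(\mathsf{Inj}\mid|\gamma|=n)$. For BP, Section 4 shows that $b_n\asymp\Xi^{-1}$ and that the sequence $b*b$ is bounded.

**Reduction to $\pi_n$.** The bound (6.1) holds coefficientwise. Summed over $x$, it is $\chi^2$ times a series whose value at $z_0$ is $O(\Xi^2/V)$. So $n$-edge torus arms with a winding cycle have $z_c$-weight $O(\Xi^2/V)=o(b_n)$. Since $\|\omega\|\asymp n$, and $\|\omega\|/n\to\alpha$ in probability, we get
$$a_n^{\mathbb T}/a_n=\pi_n+o(1).$$

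Averaging Proposition 10 over $x\in\Lambda$ shows that $t\mapsto\pi_{\lfloor t\sqrt V\rfloor}$ converges weakly to $e^{-\kappa t^2/2}$. It remains to prove asymptotic equicontinuity.

**Equicontinuity.** Add $k$ marks. Let $\Phi$ be the indicator that the parts of $\gamma^-$ contain no distinct congruent vertices. Then $\Phi$ differs from $1_{\mathsf{Inj}}$ only if a congruent pair involves a terminal arm. By Lemma 7, it suffices to show that this has conditional probability tending to $0$ as $r\to\infty$ and then $k\to\infty$.

For BP, let $Z$ be the number of congruent pairs. By the path inequality, the generating function of arms weighted by $Z$ is bounded coefficientwise by
$$\chi^2\sum_{u\ne0}\big(2G^{*3}(ru)+\chi\,G^{*2}(ru)\big).$$
As above, this gives $b_n\,\mu[Z\mid|\gamma|=n]\le C\Xi^3/V$, so $\mu[Z\mid|\gamma|=n]\le C$. By symmetry of the marks, a given vertex lies in a terminal arm with probability at most $3/k$. The probability in question is therefore at most $C/k$.

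For SAW, fix $\epsilon>0$. With probability tending to $1$ as $k\to\infty$, the terminal arms lie in the last $\epsilon n$ steps. Cut the walk at a congruent pair and use $a_j\asymp z_c^{-j}$. The expected number of pairs involving the last $\epsilon n$ steps is at most
$$C\epsilon n\sum_{u\ne0}G(ru)\le C\epsilon .$$
Let $\epsilon\to0$. ∎
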